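\documentclass[11pt,leqno]{amsart}

\usepackage{amsmath,amssymb,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\ssc}{\mathsf{c}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Id}{\operatorname{Id}}
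\def\<{\langle}
\def\>{\rangle}

\title{Linear instability of viscoelastic pipe flow without inertia}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the pressure driven flow of an Oldroyd-B fluid along a straight pipe. For dilute solutions and large Weissenberg numbers, we show that a family of eigenvalues of the linearized equations is governed by a local model attached to the maximum of the velocity. We then prove that this model has a growing mode when the maximum is nearly isotropic. It follows that viscoelastic Hagen--Poiseuille flow can be linearly unstable at any Reynolds number, zero included. The same is true in a square duct.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Motivations}

The stability of the flow in a pipe is one of the oldest questions of fluid mechanics. For a Newtonian fluid, the Hagen--Poiseuille flow is believed to be linearly stable at all Reynolds numbers, and Chen--Wei--Zhang \cite{CWZ} proved this when the Reynolds number is large. Dissolved polymers create a tension along the streamlines, which can destabilize a flow without any inertia if the streamlines are curved \cite{LSM}. Straight streamlines were long thought to exclude such a linear instability. For instance, Renardy \cite{Re} showed that the creeping plane Couette flow of an upper convected Maxwell fluid has no unstable eigenvalue. The fluctuations observed at small Reynolds number in pipes \cite{BIAK} and microchannels \cite{PMWA} have accordingly been attributed to finite amplitude perturbations of a linearly stable state \cite{MvS}.

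This view was revised when Garg--Chaudhary--Khalid--Shankar--Subramanian \cite{GCKSS} found numerically that the pipe flow of an Oldroyd-B fluid has an unstable \emph{centre mode}, which travels almost at the maximal speed of the fluid. Its domain of instability was computed in \cite{CGSS}, and a formal asymptotic description was given in \cite{DZ}. In these works inertia is essential: the smallest critical Reynolds number found in \cite{CGSS} is about $60$. In a plane channel, Khalid--Shankar--Subramanian \cite{KSS} followed the centre mode numerically down to Reynolds number zero for very dilute solutions (see also the formal analysis of Kerswell--Page \cite{KP}). We are not aware of such a continuation for the pipe, and we refer to \cite{CS,Da} for surveys. Two questions thus remain: to prove that viscoelastic pipe flow is linearly unstable for some values of the parameters, and to decide whether inertia is needed. We answer both in Theorem \ref{t3}: the flow is unstable, and inertia is not needed.

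Our starting point is the work of Arnaiz--Bony--Michel \cite{ABM} on $-h^{2}\Delta+iV$. They show that the leftmost eigenvalues of this operator are those of homogeneous models, obtained by zooming on the critical points of $V$. The rest of the domain is controlled by an auxiliary operator, made invertible by adding a positive potential near these points. In a pipe, the transport of the elastic stress acts on each axial Fourier mode as an imaginary potential, with a critical point where the velocity is maximal. Although the stress does not diffuse, the same strategy applies and isolates a model which can be analysed by hand.

\subsection{Framework and main result}

Let $X\subset\R^{2}$ be a bounded connected Lipschitz open set, whose points are denoted $x=(x_{1},x_{2})$. In the pipe $X\times\R$, the velocity $v$, the pressure $\pi$ and the conformation tensor $\sC$ of an Oldroyd-B fluid satisfy
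\begin{equation}\label{ob}
\left\{\begin{aligned}
&\sR(\partial_{t}v+v\cdot\nabla v)+\nabla\pi=\beta\Delta v+\frac{1-\beta}{\sW}\nabla\cdot\sC,\qquad \nabla\cdot v=0,\\
&\partial_{t}\sC+v\cdot\nabla\sC-(\nabla v)\sC-\sC(\nabla v)^{t}=-\frac{1}{\sW}(\sC-\Id),
\end{aligned}\right.
\end{equation}
with $v=0$ on the wall and $(\nabla v)_{ij}=\partial_{j}v_{i}$. Here $\sR\geq0$ is the Reynolds number, $\sW>0$ is the Weissenberg number and $\beta\in\,]0,1[$ is the ratio of the solvent viscosity to the total viscosity. A solution is dilute when $\beta$ is close to $1$.

Let $U\in H^{1}_{0}(X)$ solve $-\Delta U=4$, and set $N_{U}=e_{3}\otimes(\nabla U,0)$, where $(a\otimes b)_{ij}=a_{i}b_{j}$. Since $N_{U}^{2}=0$, the Poiseuille flow
\begin{equation*}
v=U(x)e_{3},\qquad\pi=-4x_{3},\qquad\overline{\sC}=\Id+\sW(N_{U}+N_{U}^{t})+2\sW^{2}|\nabla U|^{2}e_{3}\otimes e_{3}
\end{equation*}
is a steady solution of \eqref{ob}. We work under the following hypothesis.

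\begin{assumption}[Non-degenerate maximum]\label{h1}
The function $U$ is Lipschitz on $\overline{X}$ and reaches its maximum at a single point, taken as the origin. The matrix $A=-\frac12\nabla^{2}U(0)$ is positive definite.
\end{assumption}

\begin{example}\label{e1}
In the unit disc, $U=1-|x|^{2}$ is the Hagen--Poiseuille profile and $A=\Id$. In an ellipse with semi-axes $a,b$, the function $U$ is again quadratic and $A=2(a^{2}+b^{2})^{-1}\operatorname{diag}(b^{2},a^{2})$.
\end{example}

\begin{example}\label{e2}
Let $X$ be convex and invariant under the rotation of angle $2\pi/n$ about $0$, with $n\geq3$; the square is an example. Comparison with the solution in a strip gives $U\leq C\dist(\cdot,\partial X)$, so $U$ is Lipschitz by interior gradient estimates. The symmetry forces $\nabla U(0)=0$ and $A=\Id$. Since $\sqrt{U}$ is concave \cite{ML}, the strict local maximum $0$ is the only global one. Thus Assumption \ref{h1} holds.
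\end{example}

For $k>0$, we write $\nabla_{k}=(\partial_{1},\partial_{2},ik)$ and $u=(u_{\perp},u_{3})\in\C^{2}\times\C$. For a symmetric matrix field $T$, let
\begin{equation*}
S^{k}_{T}(u)=(\nabla_{k}u)T+T(\nabla_{k}u)^{t}-(u_{\perp}\cdot\nabla)T .
\end{equation*}
A perturbation $e^{\lambda t+ikx_{3}}(u,p,\ssc)(x)$ solves the linearization of \eqref{ob} at the Poiseuille flow iff
\begin{equation}\label{lin}
\left\{\begin{aligned}
&\sR(\lambda+ikU+N_{U})u+\nabla_{k}p=\beta(\Delta-k^{2})u+\frac{1-\beta}{\sW}\nabla_{k}\cdot\ssc,\qquad\nabla_{k}\cdot u=0,\\
&(\lambda+\sW^{-1}+ikU)\ssc-N_{U}\ssc-\ssc N_{U}^{t}=S^{k}_{\overline{\sC}}(u).
\end{aligned}\right.
\end{equation}
We denote by $\sigma_{k}$ the set of $\lambda\in\C$ for which \eqref{lin} has a solution with $0\neq u\in H^{1}_{0}(X)$, $p\in L^{2}(X)$ and $\ssc\in L^{2}(X)$ symmetric. The flow is \emph{linearly unstable} if $\sigma_{k}$ meets $\{\re\lambda>0\}$ for some $k$.

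We shall look at the scale $1/k$ around the maximum of $U$. The natural parameters are then
\begin{equation}\label{par}
h=\frac1k,\qquad\mu=\frac{k}{\sW},\qquad\kappa=\frac{\sR}{\beta k^{3}},\qquad\gamma=\frac{8(1-\beta)\sW}{\beta k}.
\end{equation}
They measure the influence of the wall, the relaxation of the polymers, the inertia and the elastic tension, in this order. When only the last one is kept, $U$ is replaced by its homogeneous part $\CV(y)=-Ay\cdot y$, and \eqref{lin} will reduce to the model problem on $\R^{2}$
\begin{equation}\label{mod}
\left\{\begin{aligned}
&(1-\Delta)u+\frac{\gamma}{4}|\nabla\CV|^{2}\xi+\nabla_{1}p=0,\qquad\nabla_{1}\cdot u=0,\\
&(z+i\CV)\xi-(\xi_{\perp}\cdot\nabla\CV)e_{3}=u.
\end{aligned}\right.
\end{equation}
For $\re z>0$, the second line determines $\xi$ from $u$. Let $\Lambda(A,\gamma)$ be the set of $z$ with $\re z>0$ for which \eqref{mod} has a solution with $0\neq u\in H^{1}(\R^{2})$ and $p\in L^{2}(\R^{2})$.

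\begin{proposition}\label{p1}
For $A$ positive definite and $\gamma>0$, the set $\Lambda(A,\gamma)$ has no accumulation point in $\{\re z>0\}$.
\end{proposition}

\begin{theorem}[Localization of eigenvalues]\label{t1}
Let Assumption \ref{h1} hold. Fix $\gamma_{0}>0$, $\delta>0$ and a compact set $\Omega\subset\{\re z>0\}$. There exists $\varepsilon>0$ such that, whenever $h+\mu+\kappa+|\gamma-\gamma_{0}|\leq\varepsilon$, the following holds.

$i)$ If $z\in\Omega$ and $-ikU(0)+hz\in\sigma_{k}$, then $\dist(z,\Lambda(A,\gamma_{0}))<\delta$.

$ii)$ If $z_{0}\in\Omega\cap\Lambda(A,\gamma_{0})$, then $-ikU(0)+hz\in\sigma_{k}$ for some $z$ with $|z-z_{0}|<\delta$.
\end{theorem}

Several ingredients of this statement come from earlier work. The scaling $k\sim\sR^{1/3}$ of the centre mode was observed in \cite{GCKSS,CGSS}. The limit $\sW\to+\infty$ with $(1-\beta)\sW$ fixed is the one of \cite{KSS,KP}. In this limit the stress behaves like a frozen magnetic field, an analogy developed by Ogilvie--Proctor \cite{OP} (see also Rallison--Hinch \cite{RH}), and $\xi$ is the Lagrangian displacement of Frieman--Rotenberg \cite{FR}. A different gluing method for localized instabilities was used by Albritton--O\.za\'nski \cite{AO} for inviscid vortices.

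\subsection{Spectrum of the model operator}

Theorem \ref{t1} gives an instability only if $\Lambda(A,\gamma)$ is not empty. This is the central point of the paper, and it is proved in Section \ref{s3}.

\begin{theorem}[Growing mode of the model]\label{t2}
For $\gamma$ large enough, $\Lambda(\Id,\gamma)$ contains a point $z_{\gamma}$, associated with an axisymmetric solution of \eqref{mod}, such that
\begin{equation*}
z_{\gamma}=\frac{4+o(1)}{\gamma\,\log\gamma\,\log\log\gamma}\qquad\text{as }\gamma\to+\infty .
\end{equation*}
\end{theorem}

The two logarithms are related to the fact that the cross-section is two-dimensional (see Remark \ref{r1}). To our knowledge, this branch of eigenvalues has not been described before, even formally. It persists under small anisotropy.

\begin{corollary}\label{c1}
There exist absolute constants $\gamma_{*},\delta_{*}>0$ such that $\Lambda(A,\gamma_{*})\neq\emptyset$ for every positive definite $A$ with $|A-\Id|\leq\delta_{*}$.
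\end{corollary}

\subsection{Application to the stability of pipe flow}

We can now answer the two questions raised above.

\begin{theorem}[Elastic instability]\label{t3}
Let Assumption \ref{h1} hold with $|A-\Id|\leq\delta_{*}$. There exist $\beta_{0}<1$ and $C_{0},c_{0}>0$, depending only on $X$, with the following property. If
\begin{equation}\label{cond}
\beta_{0}\leq\beta<1,\qquad\sR\geq0,\qquad(1-\beta)\sW\geq C_{0}(1+\sR)^{1/3},
\end{equation}
then the Poiseuille flow is linearly unstable. More precisely, let $k_{0}=8(1-\beta)\sW/(\beta\gamma_{*})$. For all $k\in[k_{0},(1+c_{0})k_{0}]$, there exists $\lambda\in\sigma_{k}$ such that
\begin{equation*}
\re\lambda\geq\frac{c_{0}}{(1-\beta)\sW}\qquad\text{and}\qquad|\lambda+ikU(0)|\leq\frac{C_{0}}{k}.
\end{equation*}
\end{theorem}

By Examples \ref{e1} and \ref{e2}, this applies to the circular pipe, to all regular polygons and to ellipses of small eccentricity. The value $\sR=0$ is allowed, and $\beta_{0}$ is independent of $\sR$. Hence every sufficiently dilute Oldroyd-B fluid is unstable in these pipes at all large Weissenberg numbers, whatever the Reynolds number. The unstable wavenumbers fill an interval of length $c_{0}k_{0}$, so the conclusion also holds in a periodic pipe of given length, after increasing $C_{0}$. In the circular pipe the mode can be taken axisymmetric (see Remark \ref{r0}).

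In terms of the elasticity number $E=\sW/\sR$, the last condition in \eqref{cond} reads $\sR\gtrsim((1-\beta)E)^{-3/2}$ for $\sR\geq1$. This is the scaling of the critical Reynolds number computed in \cite{GCKSS,CGSS}, but we do not prove that it is optimal. Our proof gives no numerical value for $\beta_{0}$ and $C_{0}$. The slow convergence in Theorem \ref{t2} suggests that $1-\beta_{0}$ is very small and $C_{0}$ very large, which would explain why the inertialess instability was not seen in these computations. We make no claim about the plane channel, strongly anisotropic sections or nonlinear instability.

\begin{proof}[Proof of Theorem \ref{t3}]
Choose $z_{0}\in\Lambda(A,\gamma_{*})$ by Corollary \ref{c1}. Let $\varepsilon$ be given by Theorem \ref{t1} for $\gamma_{0}=\gamma_{*}$, $\Omega=\{z_{0}\}$ and $\delta=\re z_{0}/2$. If $c_{0}\leq1$, \eqref{cond} holds and $k_{0}\leq k\leq(1+c_{0})k_{0}$, then \eqref{par} gives
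\begin{equation*}
|\gamma-\gamma_{*}|\leq c_{0}\gamma_{*},\qquad\mu\leq\frac{16(1-\beta_{0})}{\beta_{0}\gamma_{*}},\qquad h\leq\frac{\gamma_{*}}{8C_{0}},\qquad\kappa\leq\Big(\frac{\gamma_{*}}{8C_{0}}\Big)^{3}.
\end{equation*}
The sum of these quantities is at most $\varepsilon$ when $c_{0}$, $1-\beta_{0}$ and $1/C_{0}$ are small. We obtain $\lambda=-ikU(0)+z/k\in\sigma_{k}$ with $\re z\geq\re z_{0}/2$ and $|z|\leq2|z_{0}|$. The two estimates follow after decreasing $c_{0}$ and increasing $C_{0}$.
\end{proof}

\section{Localization of the eigenvalues}

In this section $\gamma_{0}>0$ is fixed and, enlarging it if necessary, we assume that $\Omega$ is a closed rectangle in $\{\re z>0\}$. We suppose that $z\in\Omega$, $h,\mu,\kappa\leq1$ and $\gamma_{0}/2\leq\gamma\leq2\gamma_{0}$. The constants $C$ depend only on $X$, $\gamma_{0}$ and $\Omega$. We write $\<y\>=(1+|y|^{2})^{1/2}$, and $\|\cdot\|$, $\<\cdot,\cdot\>$ are the norm and scalar product of $L^{2}$.

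\subsection{Elimination of the stress}

Let $X_{h}=h^{-1}X$, $d(y)=\dist(y,\partial X_{h})$ and
\begin{equation*}
V(y)=h^{-2}\big(U(hy)-U(0)\big),\qquad N=e_{3}\otimes(\nabla V,0).
\end{equation*}
As $h\to0$, $V$ converges to $\CV$ in $C^{1}_{\rm loc}(\R^{2})$. On $X_{h}$, we have
\begin{equation}\label{V}
C^{-1}|y|^{2}\leq-V\leq C|y|^{2},\qquad|\nabla V|\leq C|y|,\qquad|\nabla^{2}V|\leq C(1+|y|/d).
\end{equation}
The first two bounds follow from Assumption \ref{h1}. For the third one, note that $U+|x|^{2}$ is harmonic with bounded gradient. Thus $|\nabla^{2}U|\leq C/\dist(x,\partial X)$, and it remains to use $\dist(x,\partial X)+|x|\geq\dist(0,\partial X)$. Hardy's inequality holds in bounded Lipschitz domains \cite{Ne} and is invariant under dilations, so
\begin{equation}\label{hardy}
\|u/d\|\leq C\|\nabla u\|\qquad\text{for }u\in H^{1}_{0}(X_{h}).
\end{equation}

In \eqref{lin}, we set $\lambda=-ikU(0)+hz$ and we replace $(u,p,\ssc)(x)$ by $(h^{2}u,\beta hp,8\gamma^{-1}\mu^{-2}\tau)(y)$ with $x=hy$. With the notations
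\begin{equation*}
\Sigma=z+\mu+iV,\qquad\CN\tau=N\tau+\tau N^{t},\qquad B=\frac{\gamma}{4}|\nabla V|^{2},
\end{equation*}
the system becomes
\begin{gather}
\kappa(z+iV+N)u+(1-\Delta)u+\nabla_{1}p=\nabla_{1}\cdot\tau,\label{r-u}\\
(\Sigma-\CN)\tau=S^{1}_{T_{0}}(u)+S^{1}_{T_{1}}(u),\label{r-tau}
\end{gather}
where $T_{0}=Be_{3}\otimes e_{3}$, $T_{1}=\frac{\gamma}{8}(\mu^{2}\Id+\mu(N+N^{t}))$ and $u$ belongs to
\begin{equation*}
\CH_{h}=\{u\in H^{1}_{0}(X_{h};\C^{3});\ \nabla_{1}\cdot u=0\}.
\end{equation*}
Since $\re\Sigma\geq1/C$, \eqref{V} gives $|\Sigma|\geq\<y\>^{2}/C$. In particular,
\begin{equation}\label{coef}
\re\frac{B}{\Sigma}\geq0,\qquad\Big|\frac{B}{\Sigma}\Big|\leq C,\qquad\Big|\frac{BN}{\Sigma^{2}}\Big|\leq\frac{C}{\<y\>}.
\end{equation}

\begin{lemma}\label{l1}
For $u\in\CH_{h}$, equation \eqref{r-tau} has a unique solution. It is symmetric and can be written $\tau=\tau_{0}+\tau_{1}$ with $\tau_{0},\tau_{1}\in L^{2}(X_{h})$ and
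\begin{equation*}
\nabla_{1}\cdot\tau_{0}=-B\big(\Sigma^{-1}+\Sigma^{-2}N\big)u,\qquad\|\tau_{1}\|\leq C\mu\|u\|_{H^{1}}.
\end{equation*}
The map $u\mapsto\tau_{1}(u)$ is linear and holomorphic in $z$.
\end{lemma}

\begin{proof}
From $N^{2}=0$ we get $\CN^{3}=0$. Then $(\Sigma-\CN)^{-1}=\Sigma^{-1}+\Sigma^{-2}\CN+\Sigma^{-3}\CN^{2}$ preserves symmetric matrices and is bounded by $C\<y\>^{-2}$. Let $\tau_{j}=(\Sigma-\CN)^{-1}S^{1}_{T_{j}}(u)$. By \eqref{V},
\begin{equation*}
|S^{1}_{T_{0}}(u)|\leq C\<y\>^{2}\big(|u|+|u|/d\big),\qquad|S^{1}_{T_{1}}(u)|\leq C\mu\<y\>\big(|u|+|\nabla u|+|u|/d\big).
\end{equation*}
Together with \eqref{hardy}, this shows that $\tau_{0}\in L^{2}$ and gives the bound on $\tau_{1}$.

Let $\xi=(\Sigma-N)^{-1}u=(\Sigma^{-1}+\Sigma^{-2}N)u$. In other words, $u_{\perp}=\Sigma\xi_{\perp}$ and $u_{3}=\Sigma\xi_{3}-\xi_{\perp}\cdot\nabla V$. Since $\nabla\Sigma=i\nabla V$, we find $\nabla_{1}\cdot u=\Sigma\,\nabla_{1}\cdot\xi$, and therefore $\nabla_{1}\cdot\xi=0$. On the other hand,
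\begin{equation*}
S^{1}_{T_{0}}(u)=iB(u\otimes e_{3}+e_{3}\otimes u)-(u_{\perp}\cdot\nabla B)e_{3}\otimes e_{3}.
\end{equation*}
As $Ne_{3}=0$, we have $\CN(e_{3}\otimes e_{3})=0$ and $\CN(\xi\otimes e_{3}+e_{3}\otimes\xi)=N\xi\otimes e_{3}+e_{3}\otimes N\xi$. It follows that
\begin{equation*}
\tau_{0}=iB(\xi\otimes e_{3}+e_{3}\otimes\xi)-(\xi_{\perp}\cdot\nabla B)e_{3}\otimes e_{3},
\end{equation*}
whose divergence is $-B\xi+i\nabla_{1}\cdot(B\xi)e_{3}-i(\xi_{\perp}\cdot\nabla B)e_{3}=-B\xi$.
\end{proof}

Let $\omega=(h,\mu,\kappa,\gamma)$. We define a bounded operator $P_{\omega}(z)$ from $\CH_{h}$ to its antidual $\CH_{h}^{*}$ by
\begin{equation}\label{P}
\begin{aligned}
\<P_{\omega}(z)u,v\>={}&\<u,v\>_{H^{1}}+\big\<B(\Sigma^{-1}+\Sigma^{-2}N)u,v\big\>\\
&+\kappa\big\<(z+iV+N)u,v\big\>+\<\tau_{1}(u),\nabla_{1}v\>.
\end{aligned}
\end{equation}
We also allow the value $\omega_{0}=(0,0,0,\gamma_{0})$, for which $X_{0}=\R^{2}$, $V=\CV$ and the second line of \eqref{P} is absent. The estimates \eqref{coef} remain valid in this case, with constants depending on $A$ instead of $X$.

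The map $\nabla_{1}\cdot:H^{1}_{0}(X_{h};\C^{3})\to L^{2}(X_{h})$ is onto. For $h=0$, this is clear by Fourier transform. For $h>0$, the component $u_{3}$ adjusts the mean value, and every $L^{2}$ function with zero mean is the divergence of an $H^{1}_{0}$ field (see \cite[Section III.3]{Ga}). By the closed range theorem, an element of $H^{-1}$ vanishes on $\CH_{h}$ iff it equals $\nabla_{1}p$ for some $p\in L^{2}$. Thus Lemma \ref{l1} and \eqref{r-u} show that
\begin{equation}\label{equiv}
\begin{aligned}
-ikU(0)+hz\in\sigma_{k}\quad&\Longleftrightarrow\quad\operatorname{Ker}P_{\omega}(z)\neq\{0\},\\
z\in\Lambda(A,\gamma_{0})\quad&\Longleftrightarrow\quad\operatorname{Ker}P_{\omega_{0}}(z)\neq\{0\}.
\end{aligned}
\end{equation}

\subsection{Construction of an auxiliary operator}

Following \cite[Section 2.1]{ABM}, we add to $P_{\omega}(z)$ a positive potential supported near the critical point and consider
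\begin{equation*}
Q_{\omega}(z)=P_{\omega}(z)+G^{2}.
\end{equation*}
In \cite{ABM}, the imaginary potential may change sign and is handled with a multiplier adapted from Coti Zelati--Gallay \cite{CG}. Here $V\leq0$, and a constant multiplier is enough.

\begin{proposition}\label{p2}
There exist a real radial function $G\in C_{0}^{\infty}(\R^{2})$ and $\varepsilon>0$ such that $Q_{\omega}(z)$ is invertible for all $z\in\Omega$ and $\mu+\kappa\leq\varepsilon$. Moreover, $\|Q_{\omega}(z)^{-1}\|_{\CH_{h}^{*}\to\CH_{h}}\leq3$. This includes the case $\omega=\omega_{0}$.
\end{proposition}

\begin{proof}
By \eqref{coef}, we can fix $\theta\in\,]0,1]$ and then $G$, independently of $\omega$ and $z$, such that
\begin{equation*}
\re\Big((1+i\theta)\frac{B}{\Sigma}\Big)\geq-\frac18\qquad\text{and}\qquad\sqrt2\,\Big|\frac{BN}{\Sigma^{2}}\Big|\leq\frac18+G^{2}.
\end{equation*}
Since $\re((1+i\theta)iV)=\theta|V|$, the inertial term satisfies, by \eqref{V},
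\begin{equation*}
\re\Big((1+i\theta)\kappa\big\<(z+iV+N)u,u\big\>\Big)\geq\kappa\int\Big(\frac{\theta|y|^{2}}{C}-C|y|-C\Big)|u|^{2}dy\geq-C\kappa\|u\|^{2}.
\end{equation*}
Adding these inequalities and using Lemma \ref{l1}, we get
\begin{equation*}
\re\big((1+i\theta)\<Q_{\omega}(z)u,u\>\big)\geq\Big(\frac34-C\kappa-C\mu\Big)\|u\|_{H^{1}}^{2}\geq\frac12\|u\|_{H^{1}}^{2}
\end{equation*}
if $\varepsilon$ is small. The Lax--Milgram theorem gives the result.
\end{proof}

\subsection{Reduction to a neighborhood of the critical point}

For $h$ small, $\supp G\subset X_{h}$. We can then compare the pipe with the model through the Birman--Schwinger operators
\begin{equation*}
K_{\omega}(z)=GQ_{\omega}(z)^{-1}G,
\end{equation*}
which all act on the same space $L^{2}(\R^{2};\C^{3})$. They are compact by the Rellich theorem, continuous on $\Omega$ and holomorphic in its interior. If $P_{\omega}(z)u=0$, then $u=Q_{\omega}(z)^{-1}G^{2}u$, and $f=Gu$ satisfies $f=K_{\omega}(z)f$. Conversely, if $f=K_{\omega}(z)f$, then $u=Q_{\omega}(z)^{-1}Gf$ satisfies $Gu=f$ and $P_{\omega}(z)u=0$. By the Fredholm alternative,
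\begin{equation}\label{BS}
\operatorname{Ker}P_{\omega}(z)\neq\{0\}\quad\Longleftrightarrow\quad1-K_{\omega}(z)\text{ is not invertible}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{p1}]
For $\omega=\omega_{0}$ and $z>0$, we have $|B\Sigma^{-2}N|\leq C|y|^{3}/(z^{2}+|y|^{4})\leq Cz^{-1/2}$, where $C$ depends only on $A$ and $\gamma_{0}$. Since $\re(B/\Sigma)\geq0$, the operator $P_{\omega_{0}}(z)$ is injective for some large $z>0$. The analytic Fredholm theorem, applied to $1-K_{\omega_{0}}$ in arbitrarily large rectangles $\Omega$ containing this point in their interior, gives the result.
\end{proof}

\begin{proposition}\label{p3}
We have $\sup_{z\in\Omega}\|K_{\omega}(z)-K_{\omega_{0}}(z)\|\to0$ as $\omega\to\omega_{0}$.
\end{proposition}

\begin{proof}
If not, there exist sequences $\omega_{j}\to\omega_{0}$, $z_{j}\to z$ in $\Omega$ and $f_{j}\rightharpoonup f$ with $\|f_{j}\|=1$, such that $\|(K_{\omega_{j}}(z_{j})-K_{\omega_{0}}(z_{j}))f_{j}\|$ stays bounded away from $0$. By compactness and continuity, $K_{\omega_{0}}(z_{j})f_{j}\to K_{\omega_{0}}(z)f$.

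Let $u_{j}=Q_{\omega_{j}}(z_{j})^{-1}Gf_{j}$, extended by $0$ to $\R^{2}$. By Proposition \ref{p2}, a subsequence converges weakly in $\CH_{0}$ to some $u$. Consider $v\in\CH_{0}\cap C_{0}^{\infty}$, which belongs to $\CH_{h_{j}}$ for $j$ large. On the support of $v$, the coefficients in the first line of \eqref{P} converge uniformly to those of the model, and the second line is $\CO(\kappa_{j}+\mu_{j})$. Therefore
\begin{equation}\label{lim}
\<Q_{\omega_{0}}(z)u,v\>=\<Gf,v\>.
\end{equation}
Such functions $v$ are dense in $\CH_{0}$. Indeed, let $\chi_{n}=\chi(\cdot/n)$ with $\chi\in C_{0}^{\infty}$ equal to $1$ near $0$. Any $v\in\CH_{0}$ is the limit of $(\chi_{n}v_{\perp},\chi_{n}v_{3}+i\nabla\chi_{n}\cdot v_{\perp})\in\CH_{0}$, and these fields can be mollified. Hence \eqref{lim} means that $u=Q_{\omega_{0}}(z)^{-1}Gf$. By the Rellich theorem, $K_{\omega_{j}}(z_{j})f_{j}=Gu_{j}$ tends to $Gu=K_{\omega_{0}}(z)f$ along the subsequence, a contradiction.
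\end{proof}

\subsection{Proof of Theorem \ref{t1}}

We use an operator version of the Hurwitz theorem.

\begin{lemma}\label{l2}
Let $F_{j},F$ be holomorphic near a closed disc $\overline{D}$ of center $z_{0}$, with values in the bounded operators between two Hilbert spaces. Assume that $F_{j}\to F$ in norm, uniformly on $\overline{D}$, and that $F$ is invertible on $\partial D$ but not at $z_{0}$. Then, for $j$ large, $F_{j}$ is not invertible at some point of $D$.
\end{lemma}

\begin{proof}
For $j$ large, $F_{j}^{-1}$ exists on $\partial D$ and is bounded there by a constant $M$ independent of $j$. If $F_{j}$ were invertible on $\overline{D}$ for infinitely many $j$, the maximum principle would give $\|F_{j}(z_{0})^{-1}\|\leq M$ for these $j$. Then $F(z_{0})$ would be invertible.
\end{proof}

By \eqref{equiv} and \eqref{BS}, $1-K_{\omega_{0}}$ is invertible on the compact set $\{z\in\Omega;\ \dist(z,\Lambda(A,\gamma_{0}))\geq\delta\}$. By Proposition \ref{p3}, so is $1-K_{\omega}$ for $\omega$ close to $\omega_{0}$. This proves $i)$.

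By Proposition \ref{p1}, there are only finitely many points $z_{0}$ to consider in $ii)$. We may assume that they are interior to the rectangle. Around each of them, choose a closed disc of radius less than $\delta$, contained in the interior of the rectangle, which meets $\Lambda(A,\gamma_{0})$ only at $z_{0}$. Then $ii)$ follows from Lemma \ref{l2} applied to $F_{j}=1-K_{\omega_{j}}$ along any sequence $\omega_{j}\to\omega_{0}$, together with \eqref{equiv} and \eqref{BS}. \qed

\begin{remark}\label{r0}
If $X$ is a disc, all the operators above commute with the rotations about the axis, since $G$ is radial. The argument can then be restricted to axisymmetric fields, and an axisymmetric solution of \eqref{mod} yields axisymmetric solutions of \eqref{lin}.
\end{remark}

\section{The case of an isotropic maximum}\label{s3}

We now take $A=\Id$, so that \eqref{mod} reads
\begin{equation}\label{iso}
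(1-\Delta)u+\gamma|y|^{2}\xi+\nabla_{1}p=0,\qquad\nabla_{1}\cdot u=0,\qquad u=(z-i|y|^{2})\xi+2(y\cdot\xi_{\perp})e_{3}.
\end{equation}

\subsection{Reduction to a differential equation}

The coefficients of \eqref{iso} are polynomials of degree two. Its Fourier transform is thus a differential system of order two, which becomes scalar for axisymmetric fields. For $s\geq0$, let
\begin{equation*}
q(s)=1+\frac{i}{s+\gamma^{-1}}.
\end{equation*}

\begin{lemma}\label{l3}
Let $\re z>0$ and $\zeta=i\gamma z/4$. Assume that $g\in C^{\infty}([0,+\infty[)$ is a non-zero solution of
\begin{equation}\label{ode}
\Big(\frac{g'}{q}\Big)'=\frac{\zeta}{sq^{2}}\,g
\end{equation}
on $]0,+\infty[$, such that $g(0)=0$ and $\int_{1}^{\infty}(|g'|^{2}+|g|^{2}/s)\,ds<+\infty$. Then \eqref{iso} has a non-zero axisymmetric solution, and $z\in\Lambda(\Id,\gamma)$.
\end{lemma}

\begin{proof}
Let $\eta\in\R^{2}$ be the Fourier variable, $\rho=|\eta|^{2}$ and $F(\rho)=g(\rho/\gamma)$. Since $q(\rho/\gamma)=1+i\gamma/(1+\rho)$, equation \eqref{ode} becomes
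\begin{equation}\label{odeF}
4\rho\Big(1+\frac{i\gamma}{1+\rho}\Big)F''+\frac{4i\gamma\rho}{(1+\rho)^{2}}F'=izF.
\end{equation}
We define a non-zero tempered distribution $\xi$ by
\begin{equation*}
\widehat{\xi}(\eta)=\Big(-\frac{F(\rho)}{\rho}\,\eta,\ F(\rho)\Big),
\end{equation*}
which is a smooth function since $F(0)=0$. Let $u$ be given by the last equation of \eqref{iso}. We have
\begin{equation*}
\Delta_{\eta}F=4\rho F''+4F',\qquad\Delta_{\eta}\Big(\frac{F}{\rho}\eta\Big)=4F''\eta,\qquad\nabla_{\eta}\cdot\Big(\frac{F}{\rho}\eta\Big)=2F'.
\end{equation*}
The Fourier transform turns $y$ into $i\nabla_{\eta}$, and so
\begin{equation*}
\widehat{|y|^{2}\xi}=\big(4F''\eta,\ -4\rho F''-4F'\big),\qquad\widehat{u}=\Big(-\frac{\Phi}{\rho}\,\eta,\ \Phi\Big)\quad\text{with}\quad\Phi=zF+4i\rho F''.
\end{equation*}
In particular, $\nabla_{1}\cdot u=0$.

Let $m=(1-\Delta)u+\gamma|y|^{2}\xi$. For $\eta\neq0$, the vector $\widehat{m}(\eta)$ lies in the plane spanned by $(\eta,0)$ and $e_{3}$, and
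\begin{equation}\label{m}
\widehat{m}\cdot(-\eta,\rho)=(1+\rho)^{2}\Phi-4\gamma\rho\big((1+\rho)F''+F'\big).
\end{equation}
After division by $i(1+\rho)^{2}$, the right hand side is the difference of the two sides of \eqref{odeF}. It vanishes, which means that $\widehat{m}(\eta)$ is parallel to $(\eta,1)$.

Inserting $4\rho F''=-i(\Phi-zF)$ in \eqref{m}, we also obtain
\begin{equation*}
(1+\rho+i\gamma)\Phi=i\gamma zF+\frac{4\gamma\rho}{1+\rho}F'.
\end{equation*}
Thus $|\widehat{u}|\leq C_{\gamma,z}(|F|+|F'|)/\rho$ for $\rho\geq1$, and the hypothesis on $g$ shows that $\int(1+\rho)|\widehat{u}|^{2}d\eta<+\infty$. Hence $u\in\CH_{0}$. As $z-i|y|^{2}$ does not vanish, $\xi$ is recovered from $u$ by the second line of \eqref{mod}. This implies $u\neq0$ and, by \eqref{coef}, $|y|^{2}\xi\in L^{2}$. Finally, $m\in H^{-1}$ vanishes on $\CH_{0}$, because $\widehat{v}\cdot(\eta,1)=0$ for all $v\in\CH_{0}$. Therefore $m=-\nabla_{1}p$ with $p\in L^{2}$.
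\end{proof}

\subsection{Solutions near zero and near infinity}

For $\gamma$ large, we set
\begin{equation}\label{scale}
L=\log\gamma,\qquad\alpha=\frac{1}{L\log L},\qquad\zeta=i\alpha w,\qquad\text{that is}\qquad z=\frac{4\alpha w}{\gamma},
\end{equation}
with $|w-1|\leq1/2$. In particular, $\re z>0$ and $\arg\zeta\in[\pi/3,2\pi/3]$. From now on, the constants are independent of $\gamma$ and $w$. By holomorphic in $w$, we mean continuous on this closed disc and holomorphic inside.

\begin{lemma}\label{l4}
For $\gamma$ large, \eqref{ode} has a solution $g_{-}\in C^{\infty}([0,1])$ with $g_{-}(0)=0$, such that $g_{-}(1)$ and $g_{-}'(1)$ are holomorphic in $w$ and
\begin{equation*}
\frac{g_{-}'(1)}{q(1)}=1+\CO\Big(\frac{1}{\log L}\Big),\qquad g_{-}(1)=iL\Big(1+\CO\Big(\frac{1}{\log L}\Big)\Big).
\end{equation*}
\end{lemma}

\begin{proof}
We look for $g_{-}(s)=\int_{0}^{s}qf\,dt$, where $f\in C([0,1])$ solves
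\begin{equation*}
f=1+\zeta Jf,\qquad Jf(s)=\int_{0}^{s}\frac{1}{rq(r)^{2}}\int_{0}^{r}q(t)f(t)\,dt\,dr.
\end{equation*}
On $[0,1]$, we have $1\leq(s+\gamma^{-1})|q(s)|\leq3$. Consequently,
\begin{equation*}
\|J\|\leq3\int_{0}^{1}\frac{(r+\gamma^{-1})^{2}}{r}\log(1+\gamma r)\,dr\leq CL,
\end{equation*}
since the integrand is at most $4/\gamma$ for $r\leq1/\gamma$, and at most $4\log(1+\gamma)$ for $r\geq1/\gamma$. Then $\|\zeta J\|\leq C/\log L$. The Neumann series gives a solution $f$, holomorphic in $w$, with $f=1+\CO(1/\log L)$ uniformly on $[0,1]$. The estimates follow from $f=g_{-}'/q$ and
\begin{equation*}
\int_{0}^{1}q\,ds=1+i\log(1+\gamma),\qquad\int_{0}^{1}|q|\,ds\leq CL.
\end{equation*}
Lastly, $g_{-}(s)/s=\int_{0}^{1}(qf)(ts)\,dt$ is as regular as $f$, and $f'=\zeta q^{-2}g_{-}/s$. By induction, $f$ and $g_{-}$ are smooth on $[0,1]$.
\end{proof}

\begin{lemma}\label{l5}
For $\gamma$ large, \eqref{ode} has a solution $g_{+}$ on $[1,+\infty[$ with $\int_{1}^{\infty}(|g_{+}'|^{2}+|g_{+}|^{2}/s)\,ds<+\infty$ and $g_{+}(1)=1$, such that $g_{+}'(1)$ is holomorphic in $w$ and
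\begin{equation*}
\frac{g_{+}'(1)}{q(1)}=-\zeta\log\frac{1}{\alpha}+\CO(\alpha).
\end{equation*}
\end{lemma}

\begin{proof}
Let $\CE$ be the Hilbert space of the functions on $[1,+\infty[$ such that
\begin{equation*}
\|g\|_{\CE}^{2}=\int_{1}^{\infty}\Big(|g'|^{2}+\frac{\alpha}{s}|g|^{2}\Big)ds<+\infty,
\end{equation*}
and let $\CE_{0}=\{g\in\CE;\ g(1)=0\}$. We consider on $\CE$ the bounded form
\begin{equation*}
b(g,\phi)=\int_{1}^{\infty}\Big(\frac{1}{q}g'\overline{\phi'}+\frac{\zeta}{sq^{2}}g\overline{\phi}\Big)ds.
\end{equation*}
For $s\geq1$, we have $1\leq|q|\leq\sqrt2$ and $0\leq\arg q\leq\pi/4$. The arguments of $1/q$ and $\zeta/q^{2}$ thus belong to $[-\pi/4,2\pi/3]$, an interval of length $11\pi/12$ centered at $5\pi/24$. It follows that
\begin{equation}\label{coer}
\re\big(e^{-5i\pi/24}b(g,g)\big)\geq\|g\|_{\CE}^{2}/C.
\end{equation}

Let $g_{0}(s)=e^{-\alpha(s-1)}$, so that $\|g_{0}'\|^{2}=\alpha/2$. If $\phi\in\CE_{0}$, then $|\phi(s)|\leq\sqrt{s}\,\|\phi'\|$ and
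\begin{equation}\label{trial}
|b(g_{0},\phi)|+|b(\phi,g_{0})|\leq C\Big(\sqrt{\alpha}+\alpha\int_{1}^{\infty}\frac{g_{0}}{\sqrt{s}}\,ds\Big)\|\phi'\|\leq C\sqrt{\alpha}\,\|\phi\|_{\CE}.
\end{equation}
By \eqref{coer}, \eqref{trial} and the Lax--Milgram theorem, there exists $g_{1}\in\CE_{0}$, holomorphic in $w$, such that $\|g_{1}\|_{\CE}\leq C\sqrt{\alpha}$ and $g_{+}=g_{0}+g_{1}$ satisfies $b(g_{+},\phi)=0$ for all $\phi\in\CE_{0}$. This function solves \eqref{ode}. Moreover, $b(g_{+},\phi)$ depends only on $\phi(1)$. Integrating by parts against a compactly supported $\phi$ with $\phi(1)=1$, and using \eqref{trial} again, we find
\begin{equation*}
-\frac{g_{+}'(1)}{q(1)}=b(g_{+},g_{0})=b(g_{0},g_{0})+\CO(\alpha)=\zeta\int_{1}^{\infty}\frac{e^{-2\alpha(s-1)}}{sq^{2}}\,ds+\CO(\alpha).
\end{equation*}
Since $q^{-2}=1+\CO(1/s)$, the last integral equals $\log(1/\alpha)+\CO(1)$.
\end{proof}

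\subsection{Proof of Theorem \ref{t2} and Corollary \ref{c1}}

Consider the holomorphic function
\begin{equation*}
\mathcal{W}(w)=\frac{g_{-}'(1)-g_{-}(1)g_{+}'(1)}{q(1)}.
\end{equation*}
By \eqref{scale}, we have $\alpha L=1/\log L$ and $\log(1/\alpha)=\log L+\log\log L$. Lemmas \ref{l4} and \ref{l5} then yield
\begin{equation*}
\mathcal{W}(w)=1+(iL)(i\alpha w)\log\frac{1}{\alpha}+\CO\Big(\frac{1}{\log L}\Big)=1-w+\CO\Big(\frac{\log\log L}{\log L}\Big),
\end{equation*}
uniformly for $|w-1|\leq1/2$. For $\gamma$ large, Rouch\'e's theorem provides a zero $w_{\gamma}$ of $\mathcal{W}$ in this disc, and $w_{\gamma}=1+o(1)$. For $w=w_{\gamma}$, the function equal to $g_{-}$ on $[0,1]$ and to $g_{-}(1)g_{+}$ on $[1,+\infty[$ is of class $C^{1}$. It is therefore a smooth solution of \eqref{ode}, and it is non-zero since $g_{-}(1)\neq0$. By Lemma \ref{l3}, $z_{\gamma}=4\alpha w_{\gamma}/\gamma$ belongs to $\Lambda(\Id,\gamma)$. This proves Theorem \ref{t2}.

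To prove the corollary, fix $\gamma_{*}$ such that $z_{\gamma_{*}}$ exists, and write $P_{A}(z):\CH_{0}\to\CH_{0}^{*}$ for the operator \eqref{P} with $\omega=(0,0,0,\gamma_{*})$. It is a compact perturbation of an invertible operator by Proposition \ref{p2}, so it fails to be invertible exactly on $\Lambda(A,\gamma_{*})$. By Proposition \ref{p1}, there is a closed disc $\overline{D}\subset\{\re z>0\}$ centered at $z_{\gamma_{*}}$ such that $P_{\Id}$ is invertible on $\partial D$. For $A$ near $\Id$ and $z\in\overline{D}$, the derivatives of $B\Sigma^{-1}$ and $B\Sigma^{-2}N$ with respect to $A$ are bounded uniformly in $y$, because $|\Sigma|\geq\<y\>^{2}/C$. Hence $P_{A}\to P_{\Id}$ uniformly on $\overline{D}$ as $A\to\Id$. Lemma \ref{l2} shows that $\Lambda(A,\gamma_{*})$ meets $D$ for $A$ close to $\Id$. \qed

\begin{remark}\label{r1}
The sign of the growth rate can be read on the identity
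\begin{equation*}
\int_{0}^{\infty}\frac{|g'|^{2}}{q}\,ds+\frac{i\gamma z}{4}\int_{0}^{\infty}\frac{|g|^{2}}{sq^{2}}\,ds=0.
\end{equation*}
The main part of the first integral comes from $\gamma^{-1}\ll s\ll1$, where the tension dominates and $1/q\approx-is$. The main part of the second one comes from $1\ll s\ll\alpha^{-1}$, where the viscosity dominates and $q\approx1$. These two phases force $z$ to be almost positive. Each range contributes a logarithm through the weight $ds/s$, which reflects the dimension of the cross-section.
\end{remark}

\end{document}
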